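\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ca}{\mathcal A}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\title{Sieving binary forms with a prime variable to the full level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an irreducible binary form $f$ of any degree $k\geq 3$ we show that the values $f(p,n)$, with $p,n\leq N$, have level of distribution $N^{2-\delta}$ in the linear sieve. One consequence is that $p^3+2n^3$ has at most two prime factors infinitely often. For smooth moduli we reach the same level with both variables prime.
\end{abstract}

\section{Introduction}

Let $f\in\Z[x,y]$ be an irreducible binary form of degree $k$, and write $P_r$ for an integer having at most $r$ prime factors, counted with multiplicity. The values $f(m,n)$ with $m,n\leq N$ are well distributed to moduli almost as large as $N^2$. This underlies the theorem of Greaves \cite{greaves} that, in the absence of a fixed prime divisor, they include infinitely many $P_{[k/2]+1}$. For $m^3+2n^3$ Heath-Brown \cite{hb} went further and found primes.

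One would like to know whether anything is lost when a variable is required to be prime. For quadratic forms much is known. Fouvry and Iwaniec \cite{fi} retained the level $N^{2-\delta}$ for $p^2+n^2$ and proved that this form takes infinitely many prime values. Their work was extended by Lam, Schindler and Xiao \cite{lsx}, and two prime variables have been treated by Green and Sawhney \cite{gs}; see also \cite{aw}. For $k\geq 3$ Irving \cite{irving} obtained the level $N^{4/3-\delta}$ and deduced that $f(p,n)$ is infinitely often a $P_{[3k/4]+1}$. We will recover the level $N^{2-\delta}$, in every degree, for the moduli which occur in the linear sieve. This has the following consequence.

\begin{thm}\label{main}
Let $f\in\Z[x,y]$ be an irreducible form of degree $k\geq 3$ such that the values $f(1,n)$ have no fixed prime divisor. Put
$$r(k)=\left[\frac k2+1+\frac{1}{\log 3}\log\left(1+\frac{(k-2)\log 3}{6}\right)\right].$$
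For large $N$ there are $\gg N^2/(\log N)^2$ pairs of positive integers $p,n\leq N$ for which $p$ is prime and $f(p,n)$ is a $P_{r(k)}$.
\end{thm}

In particular $p^3+2n^3$ is infinitely often a $P_2$. We have $r(k)=[k/2]+1$, which is Greaves's bound for unrestricted variables, when $k=3,4,5,6,8,10$ or $12$. For all $k\leq 24$ we have $r(k)\leq [k/2]+2$. The first few values compare with those of \cite{irving} as follows.
$$\begin{array}{c|cccccccccc}
k&3&4&5&6&7&8&9&10&11&12\\ \hline
{[3k/4]+1}&3&4&4&5&6&7&7&8&9&10\\
r(k)&2&3&3&4&5&5&6&6&7&7
\end{array}$$

Our principal result is the level of distribution itself, Theorem \ref{lod}. It counts the values $f(p,n)$ divisible by $d$, with a power saving on average, as $d$ runs over the integers $ap_1\cdots p_s$ with $p_1\geq\dots\geq p_s$ and
$$a\leq N^{3/2-\delta},\qquad ap_1\cdots p_{j-1}p_j^2\leq N^{2-\delta}\quad(1\leq j\leq s).$$
These include the support of every well-factorable function of level $N^{2-\delta}$. The exponent $2$ is the natural limit, since our sequence has at most $N^2$ terms. In Theorem \ref{twoprimes} we reach the same level with both variables prime, provided that the moduli are squarefree and smooth. In that problem the classical large sieve gives only $N^{1-\delta}$. All of these results are unconditional.

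We do not obtain an asymptotic formula for prime moduli beyond $N^{3/2}$, and this is why we fall short of $[k/2]+1$ for general $k$. For those moduli we borrow the idea, from Irving's later paper \cite{irving2}, of detecting the prime variable with an upper bound sieve. That idea is responsible for the shape $k/2+O(\log k)$ of our bound, whereas the values in the table depend on the new level.

The argument of Fouvry and Iwaniec rests on the spacing of the fractions $\rho/d$, where $\rho$ is a root of a quadratic congruence. As Irving explains, the lack of an analogue in higher degree is what restricts his level. For $\rho^3\equiv2\pmod d$ Welsh \cite{welsh} has proved a spacing theorem, but it concerns the points $(\rho/d,\rho^2/d)$. We will prove an essentially optimal bound for the number of close pairs of fractions $\rho/d$, in any degree, when the moduli are smooth. The sieve needs more general moduli, and for these we compare the sum over a lattice with the sums over its sublattices. The reduction to lattices, and the use of the divisor function to control their short vectors, follow Daniel \cite{daniel} and Irving \cite{irving}.

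We write $(a;b)$ for the highest common factor, $x\sim y$ for $y\leq x<2y$, $\|x\|$ for Euclidean length and $\e(\theta)$ for $\exp(2\pi i\theta)$. The product of the primes below $z$ is $P(z)$. The form $f$ is always irreducible of degree $k\geq3$. We put $g(t)=f(1,t)$, and $\sum_{\rho\,(d)}$ denotes a sum over the roots of $g$ modulo $d$. Their number $\nu(d)$ is multiplicative and is $O(d^\epsilon)$. We fix a smooth function $W\geq0$, supported in $[0,1]$ and not identically zero. The parameter $N$ is large, and $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $f,W,\epsilon$ and on fixed exponents such as $\delta,\eta$ and $A$.

\section{A Large Sieve for Sublattices}

\subsection{Introduction}

For integers $d\geq1$ and $\rho$ let
$$\lambda(d,\rho)=\{(m,n)\in\Z^2:n\equiv\rho m\pmod d\}.$$
If $\rho$ is a root of $g$ modulo $d$ then $d\mid f(x)$ for every $x$ in this lattice. As $f(x)\ne0$ for $x\neq0$, the divisor bound gives
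\begin{equation}\label{div}
\sum_d\sum_{\rho\,(d)}1_{x\in\lambda(d,\rho)}\ll N^\epsilon\qquad(0<\|x\|\leq N^{O(1)}).
\end{equation}
A lattice $\Gamma\subseteq\Z^2$ has a basis $B_1,B_2$ in which $B_1=B_1(\Gamma)$ is a shortest nonzero vector and $\|B_1\|\|B_2\|\asymp\det\Gamma$. The number of points of a coset of $\Gamma$ in a rectangle with sides $O(N)$ is
\begin{equation}\label{count}
\frac{\text{area}}{\det\Gamma}+O\left(1+\frac N{\|B_1\|}\right).
\end{equation}

Let $G\ll1$ be a real function on $\Z^2$, supported in $[1,N]^2$, and set
$$\psi(d,\rho)=\sum_{x\in\lambda(d,\rho)}G(x).$$
The Ramanujan sum satisfies
\begin{equation}\label{ram}
\frac{c_e(l)}e=\sum_{u\mid e}\frac{\mu(u)}u1_{(e/u)\mid l}.
\end{equation}
For a root $\rho$ modulo $de$ we will study
$$\Psi(d,e,\rho)=\sum_{u\mid e}\frac{\mu(u)}u\psi\Big(\frac{de}u,\rho\Big)=\frac1e\sum_{(m,n)\in\lambda(d,\rho)}G(m,n)c_e\Big(\frac{n-\rho m}d\Big).$$
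For example $\Psi(d,p,\rho)=\psi(dp,\rho)-\psi(d,\rho)/p$. Let
$$S(D,E)=\sum_{d\sim D}\sum_{e\sim E}\sum_{\rho\,(de)}|\Psi(d,e,\rho)|,$$
and let $S^\flat(D,E)$ be the same sum with $e$ squarefree. Suppose $1\leq D,E\leq N^2$. Applying (\ref{div}) for each $u$ in (\ref{ram}) we find that, for $(m,n)\in[1,N]^2$,
\begin{equation}\label{triv}
\sum_{d\sim D}\sum_{e\sim E}\twosum{\rho\,(de)}{(m,n)\in\lambda(d,\rho)}\frac1e\Big|c_e\Big(\frac{n-\rho m}d\Big)\Big|\ll N^\epsilon.
\end{equation}
The trivial bound for $S(D,E)$ is therefore $N^{2+\epsilon}$. From now on $\alpha_m$ and $\beta_n$ denote arbitrary real sequences, supported in $[1,N]$ and bounded in modulus by $1$.

\begin{thm}\label{one}
Let $G(m,n)=\alpha_mW(n/N)$. If $D,E\geq1$ and $DE^2\leq N^2$ then
$$S(D,E)\ll N^{2+\epsilon}\left(E^{-1/2}+\Big(\frac{DE^2}{N^2}\Big)^{1/4}\right).$$
\end{thm}

If $E$ is a small power of $N$ then both variables may carry arbitrary weights.

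\begin{thm}\label{two}
Let $G(m,n)=\alpha_m\beta_n$. For each $\delta\in(0,1)$ there is an $\eta\in(0,\frac13)$, depending only on $\delta$, such that
$$S^\flat(D,E)\ll N^{2+\epsilon}E^{-\eta}$$
whenever $1\leq D\leq N^{2-\delta}$ and $1\leq E\leq N^\eta$.
\end{thm}

The idea behind both results is as follows. The values taken by $\alpha_m$ on a lattice depend only on the first column of a basis matrix. We have about $D$ lattices and about $D$ possible columns, so two lattices need never share a column. If we replace each lattice by its sublattices of index about $R$, we get about $DR^2$ lattices but only $DR$ columns. We can then remove $\alpha_m$ by Cauchy's inequality, pairing only those lattices which share a column. Such lattices have a common system of coordinates, so the large modulus $d$ is not squared in the process.

The spacing result mentioned earlier uses one ingredient of this argument, although it is not needed in later sections.

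\begin{thm}\label{spacing}
For $D,y\geq1$ let $\mathcal R(D)$ be the set of $(d,\rho)$ with $0\leq\rho<d\leq D$ and $d\mid g(\rho)$, where $d$ has no prime factor exceeding $y$. The number of pairs of elements of $\mathcal R(D)$ with $|\rho/d-\rho'/d'|\leq1/D$ is $O(D^{1+\epsilon}y)$. For any complex $a_n$ we have
$$\sum_{(d,\rho)\in\mathcal R(D)}\Big|\sum_{n\leq N}a_n\e\Big(\frac{n\rho}d\Big)\Big|\ll (D^{1+\epsilon}y)^{1/2}(D+N)^{1/2}\Big(\sum_{n\leq N}|a_n|^2\Big)^{1/2}.$$
\end{thm}

\subsection{Passing to Sublattices}

Suppose that $1\leq D,E\leq N^2$ and $(\log N)^3\leq R\leq N$, and put $Q=DR$. Let $\Lambda$ be the set of lattices $\lambda(q,\sigma)$ for which
$$q=dr,\quad d\sim D,\quad r\sim R\text{ is prime},\quad 0\leq\sigma<q,\quad d\mid g(\sigma).$$
No condition is placed on $\sigma$ modulo $r$. We have $Q\leq q<4Q$ and $\#\Lambda\ll QRN^\epsilon$. On $\lambda=\lambda(q,\sigma)$ we use coordinates $(m,j)\in\Z^2$, the corresponding point being $(m,n_\lambda)$ with
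$$n_\lambda=\sigma m+qj.$$

Fix $d,\rho,r$ and a point $(m,n)\in\lambda(d,\rho)$. It lies in $\lambda(dr,\rho+ad)$ if and only if $am\equiv(n-\rho m)/d\pmod r$. If $r\nmid m$ this has exactly one solution $a$ modulo $r$. If $r\mid m$ it has none unless $r\mid n$. Thus
\begin{equation}\label{cover}
\twosum{\sigma\bmod dr}{\sigma\equiv\rho\bmod d}1_{(m,n)\in\lambda(dr,\sigma)}=1+O(1_{r\mid m}+r1_{r\mid(m;n)}).
\end{equation}
Summing over $r$ and using (\ref{div}) we obtain
\begin{equation}\label{mult}
\#\{\lambda\in\Lambda:x\in\lambda\}\ll RN^\epsilon\qquad(0<\|x\|\leq N^{O(1)}).
\end{equation}

\begin{lem}\label{transform}
We have
$$S(D,E)=\frac TR+O\Big(\frac{N^{2+\epsilon}}R\Big),\qquad T=\sum_{\lambda\in\Lambda}\sum_{x\in\lambda}G(x)s_\lambda(x),$$
where, in the above coordinates,
$$s_\lambda=\sum_{(e,t)\in\mathcal T_\lambda}\theta_\lambda(e,t)\frac{c_e(j-tm)}e$$
with real $\theta_\lambda(e,t)\ll N^\epsilon$. Here $\mathcal T_\lambda$ is a set of pairs $e\sim E$, $t\bmod e$, with $e\mid g(\sigma+qt)$, in which each $e$ occurs $O(N^\epsilon)$ times. The same holds for $S^\flat(D,E)$, with every $e$ squarefree.
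\end{lem}

\begin{proof}
Replace the absolute values in $S(D,E)$ by signs. For each $e$ there are $\gg R/\log R$ primes $r\sim R$ not dividing $e$. We insert the left side of (\ref{cover}) in the definition of $\Psi$ and average over these primes. The error term in (\ref{cover}) has sum $O(N^2/R)$ over $[1,N]^2$, so by (\ref{triv}) the total error is $O(N^{2+\epsilon}/R)$.

Given $d,e,\rho,r,\sigma$, define $t$ by $rt\equiv(\rho-\sigma)/d\pmod e$. On $\lambda(q,\sigma)$ we then have
$$\frac{n-\rho m}d=rj+\frac{\sigma-\rho}dm\equiv r(j-tm)\pmod e,$$
and the factor $r$ does not affect the Ramanujan sum. Moreover $\sigma+qt\equiv\rho\pmod{de}$, so $e\mid g(\sigma+qt)$. Finally, for given $q,\sigma,e$ there are $O(N^\epsilon)$ choices of $d,r,\rho$.
\end{proof}

If $(e,t)\in\mathcal T_\lambda$ and $x\in\lambda$ has coordinates $(m,j)$ then
\begin{equation}\label{divides}
(e;j-tm)\mid f(x),
\end{equation}
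because $n_\lambda\equiv(\sigma+qt)m$ to this modulus. By (\ref{ram}) it follows that
\begin{equation}\label{sbound}
s_\lambda(x)\ll N^\epsilon\qquad(0<\|x\|\leq N^{O(1)}).
\end{equation}
The next lemma shows that different sets $\mathcal T_\lambda$ are almost disjoint.

\begin{lem}\label{resultant}
Let $(q,\sigma)\neq(q',\sigma')$ be pairs of integers with $q,q'>0$. The polynomials $g(\sigma+qt)$ and $g(\sigma'+q't)$ in $t$ have a nonzero resultant. It is a multiple of every $e$ modulo which they have a common root.
\end{lem}

\begin{proof}
Both are irreducible over the rationals, so if the resultant vanishes they have the same complex zeros. The map $z\mapsto\sigma'+q'(z-\sigma)/q$ then permutes the zeros of $g$. It preserves their diameter, so $q=q'$, and their sum, so $\sigma=\sigma'$. The last assertion holds because the resultant lies in the ideal of $\Z[t]$ generated by the two polynomials.
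\end{proof}

\subsection{One Arbitrary Sequence}

To prove Theorem \ref{one} we take $R=ND^{-1/2}E^{-1}$. We may assume that $R\geq(\log N)^3$, as otherwise the trivial bound is enough.

Divide $[0,1)$ into $\lceil Q\rceil$ equal intervals $I$. Let $\Lambda_I$ consist of the $\lambda\in\Lambda$ with $\sigma/q\in I$, let $K_I=\#\Lambda_I$, and put
$$\Omega_I=\{(m,j)\in\Z^2:1\leq m\leq N,\ |j+\xi m|\leq N/Q\text{ for some }\xi\in I\}.$$
Then
$$T=\sum_I\sum_{(m,j)\in\Omega_I}\alpha_m\sum_{\lambda\in\Lambda_I}W\Big(\frac{n_\lambda}N\Big)s_\lambda.$$
A point of $\Omega_I$ satisfies $|j+\xi m|\leq2N/Q$ for every $\xi\in I$. In particular $|n_\lambda|\leq8N$ for every $\lambda\in\Lambda_I$, so (\ref{mult}) gives $\sum_IK_I\#\Omega_I\ll RN^{2+\epsilon}$. We also have
$$\sum_I\#\Omega_I\leq\lceil Q\rceil\sum_{m\leq N}\int_0^1\#\{j:|j+\xi m|\leq2N/Q\}\,d\xi\ll N^2.$$
Nothing is known about the individual numbers $K_I$, so we apply Cauchy's inequality with weights $K_I+R$. Let $W_1\geq0$ be smooth and compactly supported, with $W_1\geq1$ on $[0,1]$. We get
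\begin{equation}\label{cauchy}
T^2\ll RN^{2+\epsilon}\sum_I\frac1{K_I+R}\sum_{\lambda,\lambda'\in\Lambda_I}|C(\lambda,\lambda')|,
\end{equation}
where
$$C(\lambda,\lambda')=\sum_{(m,j)\in\Z^2}W_1\Big(\frac mN\Big)W\Big(\frac{n_\lambda}N\Big)W\Big(\frac{n_{\lambda'}}N\Big)s_\lambda s_{\lambda'}.$$

\begin{lem}\label{corr}
Let $Y=QE^2N^{\epsilon-1}$. For $\lambda,\lambda'\in\Lambda_I$ we have
$$C(\lambda,\lambda')\ll N^\epsilon\Bigg(\frac{N^2}Q1_{\lambda=\lambda'}+\frac{N^2}{QE}+\twosum{x\in\lambda}{0<\|x\|\leq Y}\frac N{\|x\|}\Bigg).$$
\end{lem}

\begin{proof}
We regard $C(\lambda,\lambda')$ as a sum over $x=(m,n_\lambda)\in\lambda$. In the identity
$$n_{\lambda'}=\frac{q'}qn_\lambda+q'\Big(\frac{\sigma'}{q'}-\frac\sigma q\Big)m$$
both coefficients are at most $4$ in modulus. The product of the three smooth weights is therefore $\Phi(x/N)$, where the support and the derivatives of $\Phi$ are bounded uniformly.

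Fix $(e,t)\in\mathcal T_\lambda$ and $(e',t')\in\mathcal T_{\lambda'}$. Let $\Gamma$ be the sublattice of $\lambda$ on which $e\mid j-tm$ and $e'\mid j-t'm$, and let $\Delta=\det\Gamma\leq16QE^2$. We have
$$\frac{c_e(j-tm)c_{e'}(j-t'm)}{ee'}=\frac1{ee'}\twosum{a\bmod e}{(a;e)=1}\ \twosum{a'\bmod e'}{(a';e')=1}\e\Big(\frac{a(j-tm)}e-\frac{a'(j-t'm)}{e'}\Big).$$
Without the coprimality conditions the right side would be the indicator function of $\Gamma$. It is therefore a combination of the characters of $\lambda/\Gamma$ with coefficients in $[0,q/\Delta]$. The trivial character occurs only when $(e,t)=(e',t')$, and its coefficient is then at most $1/E$.

We apply Poisson summation on $\lambda$ to each character. The dual of $\Gamma$ is obtained by rotating $\Delta^{-1}\Gamma$ through a right angle. Hence, for any $A$, the sum of the last display against $\Phi(x/N)$ is
$$\ll\frac{N^2}{QE}1_{(e,t)=(e',t')}+\frac{N^2}\Delta\sum_{0\neq x\in\Gamma}\Big(1+\frac{N\|x\|}\Delta\Big)^{-A}.$$
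For large $A$ the terms with $\|x\|>Y$ contribute $O(N^{-100})$. Each remaining term contributes at most $N/\|x\|$.

We now sum over $(e,t)$ and $(e',t')$. The number of coincidences between them is $O(EN^\epsilon)$ if $\lambda=\lambda'$, and is $O(N^\epsilon)$ otherwise, by Lemma \ref{resultant}. If a given $x\neq0$ lies in $\Gamma$ then (\ref{divides}) shows that $e\mid f(m,n_\lambda)$ and $e'\mid f(m,n_{\lambda'})$. Both values are nonzero since $(m,j)\ne0$, so each $x$ occurs $O(N^\epsilon)$ times.
\end{proof}

We insert this in (\ref{cauchy}). For the first term we use that there are $O(Q)$ intervals, for the second that $\sum_IK_I\ll QRN^\epsilon$, and for the third that
$$\sum_{\lambda\in\Lambda}\twosum{x\in\lambda}{0<\|x\|\leq Y}\frac N{\|x\|}\ll RN^{1+\epsilon}Y$$
by (\ref{mult}). The outcome is
$$T^2\ll RN^{2+\epsilon}\Big(N^2+\frac{RN^2}E+RQE^2\Big).$$
Our choice of $R$ makes $RQE^2=N^2$. Thus $T/R\ll N^{2+\epsilon}(R^{-1/2}+E^{-1/2})$, and Theorem \ref{one} follows from Lemma \ref{transform}.

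\subsection{Two Arbitrary Sequences}

For Theorem \ref{two} we regard the lattices as the edges of a graph and count closed walks, as in the familiar moment method for matrices with random signs. Let $h$ be the least even integer with $h\geq20/\delta$, and put
$$\eta=\frac\delta{20h},\qquad R=N^{\delta/2},\qquad Z=E^{1/(6h)}.$$
Then $Q\leq N^{2-\delta/2}$ and $E^{4h+1}\leq N^{\delta/4}=R^{1/2}$. By Lemma \ref{transform} it suffices to show that $T\ll RN^{2+\epsilon}/Z$.

By (\ref{count}), (\ref{mult}) and (\ref{sbound}), the lattices with $\|B_1\|\leq Q^{1/2}/Z$ contribute to $T$ at most
$$RN^\epsilon\sum_{0<\|x\|\leq Q^{1/2}/Z}\Big(\frac{N^2}Q+\frac N{\|x\|}\Big)\ll\frac{RN^{2+\epsilon}}Z.$$
For every other lattice we fix a matrix $B_\lambda$, with entries $O(ZQ^{1/2})$, whose rows form a basis. The points of $\lambda\cap[1,N]^2$ have the form $uB_\lambda$ with
$$u\in\mathcal U=(\Z^2\cap[-U,U]^2)\setminus\{0\},\qquad U\asymp ZNQ^{-1/2}\geq N^{\delta/4}.$$
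We write $s_\lambda(u)$ for $s_\lambda(uB_\lambda)$, and $\E$ for the average over $u\in\mathcal U$.

Form a bipartite graph in which $\lambda$ is an edge joining the first column of $B_\lambda$, on the left, to its second column, on the right. There are $O(Z^2Q)=O(N^2)$ vertices. We repeatedly delete vertices of degree less than $R^{1/2}$. This removes $O(Z^2QR^{1/2})$ edges, whose contribution to $T$ is
$$\ll Z^2QR^{1/2}U^2N^\epsilon\ll Z^4R^{1/2}N^{2+\epsilon}\ll RN^{2+\epsilon}/Z.$$
Let $\Lambda'$ be the set of remaining edges, which we may suppose to be nonempty.

Call $\lambda,\lambda'\in\Lambda'$ \emph{related} if the forms $f(uB_\lambda)$ and $f(uB_{\lambda'})$ have resultant zero. By irreducibility they are then proportional, so $B_\lambda^{-1}B_{\lambda'}$ permutes the zeros of $f$ on the projective line. Since $k\geq3$ the permutation determines this matrix up to a scalar. The entries of $B_{\lambda'}$ are coprime, because $(1,\sigma')\in\lambda'$. Each edge is therefore related to at most $2\cdot k!$ edges, itself included.

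\begin{lem}\label{walk}
If $\lambda_1,\dots,\lambda_{2h}\in\Lambda'$ and $\lambda_1$ is related to none of $\lambda_2,\dots,\lambda_{2h}$ then
$$\E\prod_{i=1}^{2h}s_{\lambda_i}(u)\ll N^\epsilon/E.$$
\end{lem}

\begin{proof}
Let $H$ be the product of the resultants of $f(uB_{\lambda_1})$ with the other forms $f(uB_{\lambda_i})$, so that $0<|H|\leq N^{O(1)}$. Expanding the product gives $O(E^{2h}N^\epsilon)$ terms
$$\prod_i\frac{c_{e_i}(l_i(u))}{e_i}=\prod_p\ \prod_{i:\,p\mid e_i}\Big(1_{p\mid l_i(u)}-\frac1p\Big),$$
with coefficients $O(N^\epsilon)$. Here $l_i$ is $j-t_im$ expressed in terms of $u$, and is a primitive linear form. Each term is bounded by $1$ and has period $L=\mathrm{lcm}(e_1,\dots,e_{2h})\ll E^{2h}$. We may thus replace $\E$ by the mean over $u$ modulo $L$, with total error $O(E^{4h}N^\epsilon/U)=O(N^\epsilon/E)$.

This mean is a product of local factors, one for each $p\mid L$, and each is at most $2/p$ in modulus. We claim that if $p\mid e_1$ and $p\nmid H$ then the factor is at most $4/p^2$. It vanishes if $p$ divides no other $e_i$. Otherwise let $F(u)$ be the product of the terms at $p$ with $i\geq2$, so that the factor is
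$$p^{-2}\sum_{l_1(u)\equiv0}F(u)-p^{-3}\sum_{u}F(u),$$
the sums being over $u$ modulo $p$. The second sum is at most $2p$ in modulus. By (\ref{divides}) and the condition $p\nmid H$, the line $l_1\equiv0$ differs from each line $l_i\equiv0$ occurring in $F$. Hence $|F|\leq1/p$ at its nonzero points, and the first sum is at most $2$ in modulus. This proves the claim.

The mean is consequently $O(N^\epsilon(e_1;H)/(e_1L))$. The sum of $1/L$ over $e_2,\dots,e_{2h}$ is $O(N^\epsilon/e_1)$, and $\sum_{e_1\sim E}(e_1;H)e_1^{-2}\ll N^\epsilon/E$.
\end{proof}

Give each vertex $v$ the mass $\deg v/(2\#\Lambda')$. On the resulting probability space the operator
$$(M_u\phi)(v)=\frac1{\deg v}\sum_{\lambda=vv'}s_\lambda(u)\phi(v')$$
is self-adjoint. Let $\phi_u(v)$ be $\alpha_{u\cdot v}$ on the left and $\beta_{u\cdot v}$ on the right. The contribution of $\Lambda'$ to $T$ is
\begin{equation}\label{theta}
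\#\mathcal U\cdot\#\Lambda'\cdot\Theta\ll Z^2RN^{2+\epsilon}|\Theta|,\qquad\Theta=\E\langle\phi_u,M_u\phi_u\rangle.
\end{equation}
Since $|\phi_u|\leq1$ and $h$ is even, the spectral theorem and H\"older's inequality give $\Theta^h\leq\E\langle\phi_u,M_u^h\phi_u\rangle$.

For a walk $w$ of length $h$ let $s_w$ be the product of the $s_\lambda$ along $w$, and let $\Pr(w)$ be the probability of $w$ for the stationary simple random walk. Let $\Pr(v,v')$ be the sum of $\Pr(w)$ over the walks from $v$ to $v'$. Then
$$\Theta^h\leq\E\sum_{v,v'}\Big|\sum_{w:v\to v'}\Pr(w)s_w(u)\Big|,$$
and Cauchy's inequality yields
$$\Theta^{2h}\leq\sum_{v,v'}\ \sum_{w,w':v\to v'}\frac{\Pr(w)\Pr(w')}{\Pr(v,v')}\,\E s_w(u)s_{w'}(u).$$
The coefficients form a probability measure on the pairs $(w,w')$, with both marginals equal to $\Pr$.

Lemma \ref{walk} applies to a pair unless two steps of $w$ use related edges, or every edge of $w$ is related to an edge of $w'$. All degrees are at least $R^{1/2}$, so the first event has probability $O(R^{-1/2})$. In the second there are $O(1)$ choices of $w$ for each $w'$, and $\Pr(w)\leq R^{-h/2}$. Its probability is therefore
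$$\ll R^{-h/2}\sum_{v,v'}\sum_{w':v\to v'}\frac{\Pr(w')}{\Pr(v,v')}\ll R^{-h/2}N^4\leq N^{-1}.$$
Using (\ref{sbound}) for these exceptional pairs we conclude that $\Theta^{2h}\ll N^\epsilon/E$. Thus $\Theta\ll N^\epsilon Z^{-3}$, which with (\ref{theta}) proves Theorem \ref{two}.

\subsection{Spacing of the Roots}

We now prove Theorem \ref{spacing}. Fix $\eta>0$. At the cost of a factor $O(D^\eta)$ we may assume that $y\geq\max(4,D^\eta)$. For $1\leq X\leq D$ let $J(X)$ count the pairs in $\mathcal R(X)$ whose fractions are within $1/X$ of each other. If $K_I$ is the number of these fractions in $I=[i/X,(i+1)/X)$ then $J(X)\asymp\sum_IK_I^2$. Changing $1/X$ by a constant factor, or measuring distances modulo $1$, alters the count by at most a constant factor.

There are $O(D^\epsilon\min(X,y))$ elements with $d\leq y$. Every other modulus has a divisor $e\in(y^{1/2},y]$. Let $K_{I,e}$ count the fractions in $I$ whose modulus is a multiple of $e$. Dyadic subdivision and Cauchy's inequality give
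$$J(X)\ll D^\epsilon\Big(Xy+\max_{y^{1/2}\leq E\leq\min(X,y)}E\sum_{e\sim E}\sum_IK_{I,e}^2\Big),$$
an empty maximum being zero. The double sum counts pairs $(de,\rho)$, $(d'e,\rho')$ in a common interval. The diagonal pairs contribute $O(XD^\epsilon)$. For any other pair put $t=[\rho/d]$, $\sigma=\rho-td$ and $\sigma'=\rho'-td'$. Then $\sigma,\sigma'$ are roots modulo $d,d'\leq X/E$, with $0\leq\sigma<d$ and $|\sigma/d-\sigma'/d'|\leq2E/X$. There are $O(J(X/E))$ such quadruples. As $(d,\sigma)\neq(d',\sigma')$, Lemma \ref{resultant} leaves $O(D^\epsilon)$ choices for $e$, and hence for $\rho$ and $\rho'$. It follows that
$$\frac{J(X)}X\ll D^\epsilon\Big(y+\max_{y^{1/2}\leq E\leq X}\frac{J(X/E)}{X/E}\Big).$$
Starting from $X=D$ this recursion stops after at most $2/\eta+1$ steps, giving the first assertion. For the second we bound each exponential sum by its maximum on the relevant interval $I$, and then apply Cauchy's inequality and the classical large sieve.

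\section{Level of Distribution}

In this section we estimate
$$A_d=\twosum{x\in\Z^2}{d\mid f(x)}G(x),$$
which should be close to $X\nu(d)/d$, where now $X=\sum_xG(x)$. For $b=p_1\cdots p_s$ with $p_1\geq\dots\geq p_s$ let
$$b^*=\max_{j\leq s}p_1\cdots p_{j-1}p_j^2,\qquad1^*=1.$$
This is the function of Schinzel and Szekeres; see \cite{ten}. We have $b\leq b^*$, and $b^*$ does not increase when $b$ is replaced by a divisor.

\begin{thm}\label{lod}
Let $G(m,n)=\alpha_mW(n/N)$ and $0<\delta<1$. Let $\mathcal D$ be the set of integers $ab$ with $a\leq N^{3/2-\delta}$ and $ab^*\leq N^{2-\delta}$. Then
$$\sum_{d\in\mathcal D}\sum_{\rho\,(d)}\Big|\psi(d,\rho)-\frac Xd\Big|\ll N^{2-\delta/9}.$$
If $\alpha_m$ is supported on primes then also
$$\sum_{d\in\mathcal D}\Big|A_d-\frac{\nu(d)}dX\Big|\ll N^{2-\delta/9}.$$
\end{thm}

Every $b$ in the support of a well-factorable function of level $D$ has $b^*\leq D$. Indeed, whenever $D_1D_2=D$ with $D_1,D_2\geq1$ we can write $b=b_1b_2$ with $b_i\leq D_i$. If $D_2<p_j$ this forces $p_1\cdots p_j\leq D/D_2$, and we may let $D_2$ tend to $p_j$.

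The second assertion of the theorem follows from the first as in \cite[Lemma 3.2]{irving}. Suppose that $m$ is prime. If $m\nmid f(m,n)$ then, for each $d\mid f(m,n)$, the point $(m,n)$ lies in $\lambda(d,\rho)$ for exactly one root $\rho$. If $m\mid f(m,n)$ then $m\mid f(0,1)n$, and there are $O(N\log N)$ such points in $[1,N]^2$. So by (\ref{div}) any $G$ supported on prime $m$ satisfies
\begin{equation}\label{convert}
\sum_d\Big|A_d-\sum_{\rho\,(d)}\psi(d,\rho)\Big|\ll N^{1+\epsilon}.
\end{equation}

We first deal with the moduli below $N^{3/2}$, for which no factorisation is needed.

\begin{lem}\label{base}
If $G(m,n)=\alpha_mW(n/N)$ and $1\leq D\leq N^{3/2}$ then
$$\sum_{d\sim D}\sum_{\rho\,(d)}\Big|\psi(d,\rho)-\frac Xd\Big|\ll N^{5/4+\epsilon}D^{1/2}.$$
\end{lem}

\begin{proof}
Put $M=N^{1-\epsilon}$. Poisson summation in $n$ gives
$$\psi(d,\rho)-\frac Xd=\frac Nd\sum_m\alpha_m\sum_{0<|h|\leq d/M}\hat W\Big(\frac{hN}d\Big)\e\Big(\frac{h\rho m}d\Big)+O(N^{-100}).$$
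We replace the absolute values by signs, apply Cauchy's inequality in $m$, insert the weight $W_1(m/N)$ and use Poisson summation in $m$. The square of our sum is then $O(1+N^4D^{-2}J)$, where $J$ counts the tuples $(d,\rho,h,d',\rho',h',i)$ with $i\in\Z$ and
$$0<|h|\leq\frac dM,\qquad0<|h'|\leq\frac{d'}M,\qquad\Big|i-\frac{h\rho}d-\frac{h'\rho'}{d'}\Big|\leq\frac1M.$$
For fixed $d,\rho,d',\rho'$ the vectors $(i-h\rho/d-h'\rho'/d',h/d,h'/d')$ are distinct, nonzero and of length at most $2/M$. They lie in the dual of
$$\Gamma=\{(m,n,n')\in\Z^3:(m,n)\in\lambda(d,\rho),\ (m,n')\in\lambda(d',\rho')\}.$$

Let $L_1\leq L_2\leq L_3$ be the successive minima of $\Gamma$. Their product has order $D^2$, and the minima of the dual have orders $1/L_3,1/L_2,1/L_1$; see \cite[Chapter VIII]{cassels}. There are thus no such vectors unless $L_3\gg M$, in which case $L_1\ll DM^{-1/2}$. Since $L_1\ll D^{2/3}\leq N$, their number is then
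$$\ll\prod_{a=1}^3\Big(1+\frac{L_a}M\Big)\ll N^\epsilon\Big(\frac{L_3}N+\frac{L_2L_3}{N^2}\Big)\ll\frac{N^\epsilon D^2}{NL_1^2}.$$
A shortest vector $(m,n,n')$ of $\Gamma$ has length less than $D$, so $m\neq0$. By (\ref{div}) it arises from $O(N^\epsilon)$ choices of $d,\rho,d',\rho'$. Hence
$$J\ll\frac{N^\epsilon D^2}N\twosum{x\in\Z^3}{0<\|x\|\ll DM^{-1/2}}\frac1{\|x\|^2}\ll D^3N^{-3/2+\epsilon},$$
which gives the stated bound.
\end{proof}

To prove Theorem \ref{lod} we use the identities
\begin{equation}\label{invert}
\psi(d,\rho)=\sum_{l\mid d}\frac ld\Psi(1,l,\rho)
\end{equation}
and
\begin{equation}\label{split}
\Psi(1,de,\rho)=\twosum{u\mid d}{(u;e)=1}\frac{\mu(u)}u\Psi\Big(\frac du,e,\rho\Big).
\end{equation}
The first is M\"obius inversion. The second holds because a squarefree divisor of $de$ is uniquely the product of a divisor of $e$ and a divisor of $d$ coprime to $e$.

The term $l=1$ in (\ref{invert}) is $X/d$, and $\mathcal D$ is closed under taking divisors. The first sum in the theorem is therefore
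$$\ll N^\epsilon\twosum{l\in\mathcal D}{l>1}\sum_{\rho\,(l)}|\Psi(1,l,\rho)|.$$
For $l>1$ we have
$$\Psi(1,l,\rho)=\sum_{u\mid l}\frac{\mu(u)}u\Big(\psi\Big(\frac lu,\rho\Big)-\frac{Xu}l\Big),$$
so by Lemma \ref{base} the terms with $l\leq N^{3/2-\delta/2}$ contribute $O(N^{2-\delta/4+\epsilon})$.

If $l=ab\in\mathcal D$ is larger than this then $b=p_1\cdots p_s>N^{\delta/2}$. Take the largest $j$ for which $e=p_j\cdots p_s$ is at least $N^{\delta/4}$, and write $l=de$. Then
$$de^2=ap_1\cdots p_{j-1}p_j^2(p_{j+1}\cdots p_s)^2\leq N^{2-\delta/2}.$$
By (\ref{split}) these terms contribute $O(N^\epsilon\max S(D,E))$, the maximum being over $E\geq N^{\delta/4}$ and $DE^2\leq N^{2-\delta/2}$. Theorem \ref{one} bounds this by $O(N^{2-\delta/8+\epsilon})$, and Theorem \ref{lod} is proved.

When $a$ exceeds $N^{3/2}$ we cannot evaluate $A_a$. We can nevertheless compare it with $A_{ab}$, which is enough to sieve the multiples of $a$.

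\begin{lem}\label{relative}
Let $G(m,n)=\alpha_mW(n/N)$, with $\alpha_m$ supported on primes. For any $\delta,\eta>0$ there is a $\delta'>0$ such that
$$\sum_{a,b}\Big|A_{ab}-\frac{\nu(b)}bA_a\Big|\ll N^{2-\delta'}.$$
The sum is over coprime $a,b$ for which $ab^*\leq N^{2-\delta}$ and $(b;P(N^\eta))=1$.
\end{lem}

\begin{proof}
By (\ref{convert}) it suffices to bound the sum of $|\psi(ab,\rho)-\psi(a,\rho)/b|$ over $a,b$ and the roots modulo $ab$. With $b=p_1\cdots p_s$ as before we have
$$\psi(ab,\rho)-\frac{\psi(a,\rho)}b=\sum_{j=1}^s\frac{\Psi(ap_1\cdots p_{j-1},p_j,\rho)}{p_{j+1}\cdots p_s}.$$
Every $\Psi(d,e,\rho)$ appearing here has $e\geq N^\eta$ and $de^2\leq N^{2-\delta}$, and it receives total weight $O(N^\epsilon)$. We may therefore apply Theorem \ref{one}.
\end{proof}

Finally we let both variables be prime. Write $\nu^\times(d)$ for the number of roots of $g$ modulo $d$ which are coprime to $d$.

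\begin{thm}\label{twoprimes}
For each $\delta\in(0,1)$ there is a $\delta'>0$ such that, for every $A$,
$$\twosum{d\leq N^{2-\delta}}{d\mid P(N^{\delta'})}\Big|\#\{p,p'\leq N:d\mid f(p,p')\}-\frac{\nu^\times(d)}{\varphi(d)}\pi(N)^2\Big|\ll\frac{N^2}{(\log N)^A}.$$
\end{thm}

\begin{proof}
Let $G$ be the indicator function of the pairs of primes up to $N$, and take $\delta'=\eta/2$ with $\eta$ as in Theorem \ref{two}. Put
$$\mathcal E(d,\rho)=\psi(d,\rho)-\frac{1_{(\rho;d)=1}}{\varphi(d)}\pi(N)^2,\qquad\mathcal E_1(l,\rho)=\sum_{u\mid l}\frac{\mu(u)}u\mathcal E\Big(\frac lu,\rho\Big).$$
We have $\sum_{u\leq N^2}\mu^2(u)\nu(u)/u\ll(\log N)^k$. By (\ref{convert}), and inversion as in (\ref{invert}), it is enough to bound $\sum_l\sum_{\rho\,(l)}|\mathcal E_1(l,\rho)|$ over the same range of moduli.

For the terms with $l\leq N^{1/3}$ we use
$$\mathcal E(d,\rho)\ll N\max_{(a;d)=1}\Big|\pi(N;d,a)-\frac{\pi(N)}{\varphi(d)}\Big|+N\log N.$$
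Their contribution is acceptable by the Bombieri--Vinogradov theorem, in its standard form with weights $k^{\omega(d)}$. For $l>N^{1/3}$ we write
$$\mathcal E_1(l,\rho)=\Psi(1,l,\rho)-\pi(N)^2\prod_{p\mid l}\Big(\frac{1_{p\nmid\rho}}{p-1}-\frac1p\Big).$$
A prime dividing both $l$ and $\rho$ divides $g(0)\neq0$. The product is thus $O(l^{-2+\epsilon})$, and the second term contributes $O(N^{5/3+\epsilon})$ in total. Each such $l$ has a divisor $e\in[N^{\eta/2},N^\eta]$, so by (\ref{split}) and Theorem \ref{two} the first term contributes $O(N^{2-\eta^2/2+\epsilon})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\alpha_m$ be the indicator function of the primes in $(N/2,N]$ and let $G(m,n)=\alpha_mW(n/N)$. Then $X=(1+o(1))\hat W(0)N^2/(2\log N)$. We will apply Richert's weights \cite{richert} to the sequence $\ca=(a_l)$, where
$$a_l=\sum_{|f(x)|=l}G(x),\qquad S(\ca_d,z)=\twosum{d\mid l}{(l;P(z))=1}a_l.$$
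Fix a small $\delta>0$ and put
$$D=N^{2-\delta},\qquad z=D^{1/4},\qquad y=D^{1/(1+w)},\qquad w=\frac1{3+(k/2-1)\log3}.$$
Thus $D^{3/4}<y<D$. Constants in terms written $O(\delta)$ will be independent of $\delta$. We call an error \emph{negligible} if its total, over all the primes $p$ being considered, is $O(N^{2-\delta'})$ for some $\delta'>0$.

The prime ideal theorem gives $\sum_{p<t}\nu(p)(\log p)/p=\log t+O(1)$, and our hypothesis is that $\nu(p)<p$. The density $\nu(d)/d$ therefore has dimension $1$, and
$$V(t)=\prod_{p<t}\Big(1-\frac{\nu(p)}p\Big)\asymp\frac1{\log t}.$$
We set $C=\frac12e^\gamma V(z)$, where $\gamma$ is Euler's constant.

We require the following facts about the linear sieve \cite[Chapters 11 and 12]{opera}. The upper and lower weights $\xi^\pm_d$ of level $Q$ are the restrictions of $\mu(d)$ to those $d=p_1\cdots p_s\mid P(z)$, with $p_1>\dots>p_s$, for which $p_1\cdots p_{j-1}p_j^3<Q$ for all odd $j$ and all even $j$ respectively. If $h$ is a density of dimension at most $1$ and $c>0$ is fixed then
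\begin{align}
\sum_d\xi_d^+h(d)&\leq\Big(2e^\gamma\frac{\log z}{\log Q}+o(1)\Big)\prod_{p<z}(1-h(p))&&(z^c\leq Q\leq z^3),\label{upper}\\
\sum_d\xi_d^-h(d)&\geq\Big(\frac{e^\gamma\log3}2+o(1)\Big)\prod_{p<z}(1-h(p))&&(Q=z^4).\label{lower}
\end{align}
These remain true, uniformly, if $h$ is made to vanish on any set of primes. In both cases the weights are supported on $d^*\leq Q$. To see this, note that the condition at $j$ implies both $p_1\cdots p_{j-1}p_j^2<Q$ and $p_1\cdots p_jp_{j+1}^2<Q$, and that $p_1^2<Q$ in (\ref{lower}).

Theorem \ref{lod} therefore applies with $Q=D$ and $a=1$, giving
\begin{equation}\label{s0}
S(\ca,z)\geq(\log3+o(1))CX.
\end{equation}
For a prime $p=D^s$ with $\frac14\leq s\leq\frac34$ it applies with $Q=D/p$ and $a=p$. Apart from a negligible error we get
\begin{equation}\label{s1}
S(\ca_p,z)\leq(1+o(1))\frac{\nu(p)}p\frac{CX}{1-s}.
\end{equation}
For larger primes we lose one further factor $1/(1-s)$.

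\begin{lem}\label{large}
If $D^{3/4}<p=D^s<y$ then, apart from a negligible error,
$$S(\ca_p,z)\leq(1+O(\delta))\frac{\nu(p)}p\frac{CX}{(1-s)^2}.$$
\end{lem}

\begin{proof}
Lemma \ref{relative} does not cover very small primes, so these are sieved separately. Let $\eta=\delta/10$ and $z_0=N^{\eta^2}$. Let $h_0(d)$ be the proportion of $(m,n)$ modulo $d$ with $d\mid mf(m,n)$. For a prime $\ell$ we have $1-h_0(\ell)=(1-1/\ell)(1-\nu(\ell)/\ell)$. The fundamental lemma \cite[Chapter 6]{opera} provides upper bound sieve weights $|\xi^0_d|\leq1$, supported on the divisors $d\leq N^\eta$ of $P(z_0)$, with
$$0\leq\sum_d\xi_d^0h_0(d)\leq(1+O(\delta))V(z_0)\prod_{\ell<z_0}\Big(1-\frac1\ell\Big).$$
Let $\xi^+$ have level $D/p$, and let $b$ run over the divisors of $P(z)/P(z_0)$. Then
$$S(\ca_p,z)\leq\sum_d\sum_b\xi_d^0\xi_b^+A_{pdb}.$$
Since $pdb^*\leq DN^\eta$, Lemma \ref{relative} lets us replace $A_{pdb}$ by $A_{pd}\nu(b)/b$ with a negligible error. On the support of $G$ the number $m$ is a prime exceeding $z$, so
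$$U_p:=\sum_d\xi_d^0A_{pd}=\sum_{p\mid f(m,n)}G(m,n)\sum_{d\mid mf(m,n)}\xi_d^0\geq0.$$
By (\ref{upper}) we deduce that, apart from a negligible error,
\begin{equation}\label{up}
S(\ca_p,z)\leq(1+o(1))\frac{CU_p}{(1-s)V(z_0)}.
\end{equation}

In $U_p$ the inner sum is nonnegative for all $m,n$, so we may majorise $\alpha_m$ by $\sum_{b\mid m}\xi_b^+$ on $(N/2,N]$. As $p>N$, each point lies in $\lambda(p,\rho)$ for exactly one root $\rho$. Fix $p,\rho,b,d$ and let
$$\Gamma=\{(m,n)\in\lambda(p,\rho):b\mid m\}.$$
Its determinant $pb\leq D$ is coprime to $d$, so the condition $d\mid mf(m,n)$ selects $d^2h_0(d)$ cosets of $d\Gamma$. By (\ref{count}) and partial summation, the sum of $W(n/N)$ over their points with $N/2<m\leq N$ is
$$\frac{\hat W(0)N^2h_0(d)}{2pb}+O\Big(\frac{d^2N}{\|B_1(\Gamma)\|}\Big).$$
The vector $B_1(\Gamma)$ has length $O(D^{1/2})$, which is less than $p$, so its first coordinate is a nonzero multiple of $b$. Together with (\ref{div}) this shows that it arises from $O(N^\epsilon)$ triples $p,\rho,b$. The errors therefore total $O(N^{1+3\eta+\epsilon}D^{1/2})$, which is negligible. By (\ref{upper}) and Mertens's theorem the main terms sum to at most
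$$\frac{\nu(p)}p\cdot\frac{\hat W(0)N^2}2\cdot\frac{(2+O(\delta))V(z_0)}{\log(D/p)}=(1+O(\delta))\frac{\nu(p)}p\frac{XV(z_0)}{1-s}.$$
The lemma follows on inserting this in (\ref{up}).
\end{proof}

Combining (\ref{s1}) with Lemma \ref{large}, and summing by parts, we obtain
\begin{equation}\label{s2}
\sum_{z\leq p<y}\Big(1-\frac{\log p}{\log y}\Big)S(\ca_p,z)\leq(I+O(\delta))CX,
\end{equation}
where
\begin{align*}
I&=\int_{1/4}^{3/4}\frac{1-(1+w)s}{s(1-s)}\,ds+\int_{3/4}^{1/(1+w)}\frac{1-(1+w)s}{s(1-s)^2}\,ds\\
&=(1-w)\log3-\log(3w)+3w-1.
\end{align*}
With our choice of $w$ the quantity
$$\kappa=\frac{k(1+w)}2+\frac I{\log3}=\frac k2+1+\frac1{\log3}\log\Big(1+\frac{(k-2)\log3}6\Big)$$
has integer part $r=r(k)$.

Choose $L\asymp N^k$ so that $\ca$ is supported on $1\leq l\leq L$. Then $\log L/\log y=k(1+w)/2+O(\delta)$, which is less than $r+1$ for small $\delta$. From (\ref{s0}) and (\ref{s2}) we get
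\begin{multline}\label{final}
\sum_{(l;P(z))=1}a_l\Bigg(r+1-\frac{\log L}{\log y}-\twosum{p\mid l}{p<y}\Big(1-\frac{\log p}{\log y}\Big)\Bigg)\\
\geq(r+1-\kappa-O(\delta))CX\log3.
\end{multline}
We fix $\delta$ small enough for the right side to be $\gg N^2/(\log N)^2$.

We must still discard the $l$ divisible by $p^2$ for some $p\in[z,y)$. Since $\lambda(p^2,\rho)\subseteq\lambda(p,\rho)$, the estimates (\ref{convert}), (\ref{count}) and (\ref{div}) give
\begin{align*}
\sum_{z\leq p<y}A_{p^2}&\ll N^{1+\epsilon}+\sum_{z\leq p<y}\sum_{\rho\,(p^2)}\Big(\frac{N^2}{p^2}+\frac N{\|B_1(\lambda(p,\rho))\|}\Big)\\
&\ll N^\epsilon\Big(\frac{N^2}z+Ny^{1/2}\Big),
\end{align*}
which is negligible. For every other $l$ in (\ref{final}) the number of prime factors, with multiplicity, is at most
$$\frac{\log L}{\log y}+\twosum{p\mid l}{p<y}\Big(1-\frac{\log p}{\log y}\Big).$$
The weight of such an $l$ can therefore be positive only if $l$ is a $P_r$, and it never exceeds $r+1$. Hence $\sum_{l\in P_r}a_l\gg N^2/(\log N)^2$. Since $W$ is bounded, Theorem \ref{main} follows.

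\end{document}
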